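# Runge–Kutta schemes of order p need Θ(p^{3/2}) stages, for BSDEs and for ODEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chassagneux and Crisan showed that explicit Runge–Kutta schemes for backward stochastic differential equations (BSDEs) reach order $p$ with $p$ stages for $p\le3$, but not for $p=4$. We determine the growth of the optimal number of stages: it is $\Theta(p^{3/2})$. The lower bound also covers their implicit schemes, and the construction works for general forward diffusions. The same growth rate holds for classical explicit Runge–Kutta methods for ODEs, where the previous bounds were linear from below and quadratic from above.

## 1. Introduction

### 1.1 Setting

Let $W$ be a $d$-dimensional Brownian motion and consider, with $Y$ scalar,
$$dX_t=\mu(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad Y_t=g(X_T)+\int_t^Tf(X_s,Y_s,Z_s)\,ds-\int_t^TZ_s\,dW_s .$$
Let $\mathcal L$ be the generator of $X$ and put $Dv=\nabla v^\top\sigma$. We call the problem *smooth* if:

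- $\mu,\sigma\in C_b^\infty$;
- $f(\cdot,0,0)$ and all derivatives of $f$ of positive order are bounded;
- the equation $\partial_tu+\mathcal Lu+f(\cdot,u,Du)=0$, $u(T,\cdot)=g$, has a solution in $C_b^\infty([0,T]\times\mathbb R^d)$.

Then $Y_t=u(t,X_t)$ and $Z_t=Du(t,X_t)$. No ellipticity is assumed.

We recall the schemes of Chassagneux and Crisan [5]. Let $\mathcal B^m$ be the set of bounded measurable $\psi$ on $[0,1]$ with $\int\psi=1$ and $\int\psi(r)r^k\,dr=0$ for $1\le k\le m$. It contains a polynomial for every $m$. Put
$$H^\psi_{t,\tau}=\frac1\tau\int_t^{t+\tau}\psi\Big(\frac{s-t}\tau\Big)\,dW_s^\top,\qquad H^\psi_{t,0}=0 .$$
(In [5], $\psi$ may depend on the coordinate of $W$. This changes nothing below.)

A *$q$-stage scheme* has nodes $0=c_1<c_2\le\dots\le c_{q+1}=1$. Take a partition $\pi=(t_i)_{i=0}^n$ of $[0,T]$ with steps $h_i=t_{i+1}-t_i$ and mesh $|\pi|$, and put $t_{i,j}=t_{i+1}-c_jh_i$. The scheme starts from $(Y_n,Z_n)=(g,Dg)(X_T)$. One step sets $(Y_{i,1},Z_{i,1})=(Y_{i+1},Z_{i+1})$ and, for $2\le j\le q+1$,
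$$\begin{aligned}
Y_{i,j}&=\mathbb E_{t_{i,j}}\Big[Y_{i+1}+h_i\sum_{k\le j}a_{jk}f_{i,k}\Big],\\
Z_{i,j}&=\mathbb E_{t_{i,j}}\Big[H^{\psi_j}_{t_{i,j},c_jh_i}Y_{i+1}+h_i\sum_{k<j}\alpha_{jk}H^{\phi_j}_{t_{i,j},(c_j-c_k)h_i}f_{i,k}\Big],
\end{aligned}\tag{1}$$
where $f_{i,k}=f(X_{t_{i,k}},Y_{i,k},Z_{i,k})$. The output is $(Y_i,Z_i)=(Y_{i,q+1},Z_{i,q+1})$. The scheme is *explicit* if all $a_{jj}=0$.

Let $(\hat Y_i,\hat Z_i)$ be the output of one step started from the exact solution. As in [5], the scheme has *order $p$* if, for every smooth problem in every dimension,
$$\sum_ih_i\Big(h_i^{-2}\,\mathbb E|\hat Y_i-Y_{t_i}|^2+\mathbb E|\hat Z_i-Z_{t_i}|^2\Big)=O(|\pi|^{2p}).$$
We call it *$p$-admissible* if $\psi_j\in\mathcal B^{p-1}$ and $\phi_j\in\mathcal B^{p-2}$ for all $j$. This is the assumption on the weights made in [5] for $p=2,3,4$.

For an ODE system $y'=F(y)$, an $s$-stage Runge–Kutta method is
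$$Y_j=y_0+h\sum_ka_{jk}F(Y_k),\qquad y_1=y_0+h\sum_jb_jF(Y_j),$$
with matrix $A=(a_{jk})$ and nodes $c=A\mathbf 1$. It is *explicit* if $A$ is strictly lower triangular, and *diagonally implicit* if $A$ is lower triangular. It has order $p$ if $y_1-y(h)=O(h^{p+1})$ for every smooth system. By Butcher's theorem [8, §II.2], this holds if and only if the elementary weight of each rooted tree with at most $p$ vertices equals the reciprocal of its density.

### 1.2 Previous results

**BSDEs.** Chassagneux and Crisan [5] constructed explicit $p$-stage schemes of order $p$ for $p\le3$. Under a nondegeneracy assumption, they proved that no explicit four-stage scheme has order four. Tang and Xiong [12] treated another class up to order three. Fang, Qiu and Zhao [6] studied a related class for $X=X_0+\sigma W$ with constant $\sigma$. They showed that Butcher's conditions with strictly monotone nodes are sufficient there, and found tableaux of orders four and five numerically. Multistep schemes of arbitrary order are due to Chassagneux [4].

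**ODEs.** Butcher proved that explicit methods need $s\ge p+1$ for $p\ge5$, $s\ge p+2$ for $p\ge7$, and $s\ge p+3$ for $p\ge8$ [1, 3]. He also gave a lower bound on $s-p$ that grows logarithmically [2]. Gragg's extrapolation gives $p^2/4+1$ stages for even $p$ [8, §II.9], and He and Huang [9] reduce this to $(p^2-2p+8)/4$. Better methods exist for particular orders, such as Stepanov's 15-stage method of order ten [11].

I know of no earlier superlinear lower bound or subquadratic construction in either setting.

### 1.3 New results

**Theorem 1 (BSDEs).** *Let $p\ge2$.*

*(a) Every $p$-admissible $q$-stage scheme of order $p$, explicit or implicit, satisfies*
$$q\ \ge\ \frac{p^{3/2}}{3\sqrt2}-\frac{3p}4 .$$
*The bound still holds if, instead of order $p$, one only assumes $\max_i\mathbb E|Y_i-Y_{t_i}|^2=O(|\pi|^{2p})$ on uniform grids for smooth problems with driver $f=z^1$.*

*(b) There is an explicit $p$-admissible scheme of order $p$ with*
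$$q\ \le\ \frac{2\sqrt2}3\,p^{3/2}+O(p^{5/4}).$$
*For every smooth problem and fixed $\kappa$, on partitions with $h_i\le\kappa h_{i+1}$ it satisfies*
$$\max_i\mathbb E|Y_i-Y_{t_i}|^2+\sum_ih_i\,\mathbb E|Z_i-Z_{t_i}|^2=O(|\pi|^{2p}).\tag{2}$$

*(c) For $p=4$, five explicit stages suffice. Thus the barrier of [5] is sharp for general forward diffusions.*

**Theorem 2 (ODEs).**

*(a) Every explicit or diagonally implicit Runge–Kutta method of order $p$ has at least $p^{3/2}/(3\sqrt2)-3p/4$ stages.*

*(b) There are integers $s_p\le\frac{2\sqrt2}3p^{3/2}+O(p^{5/4})$ such that any distinct numbers $c_1=0,c_2,\dots,c_{s_p}\in[0,1]$ are the nodes of an explicit method of order $p$. If the nodes are rational, the coefficients can be chosen rational.*

Both bounds come from one identity. Let $\mathcal P$ be the space of real polynomials in $\theta$, and $\mathcal P_k$ the subspace of degree at most $k$. Define
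$$(Jv)(\theta)=\int_0^\theta v,\qquad (Mv)(\theta)=\theta v(\theta).$$
Checking on monomials gives
$$MJ-JM=J^2.\tag{3}$$
A Runge–Kutta method imitates $(J,M)$ by a triangular matrix $A$ and a diagonal matrix $C=\operatorname{diag}(c)$. Section 2 bounds the size of such a pair from below. Sections 3 and 4 give the construction, and Sections 5 and 6 treat BSDEs.

## 2. The algebraic lower bound

A *word* $w$ is a possibly empty product of two noncommuting letters, and $|w|$ is its length. For $s\times s$ matrices $A,C$ and vectors $b,x\in\mathbb R^s$, consider the conditions
$$b^\top w(A,C)\,x=\int_0^1\big(w(J,M)1\big)(\theta)\,d\theta\qquad\text{for all }|w|\le p-1.\tag{$W_p$}$$
By linearity they extend to noncommutative polynomials of degree at most $p-1$.

A Runge–Kutta method of order $p$ satisfies $(W_p)$ with $x=\mathbf 1$. Indeed, every word has the form $C^{r_1}AC^{r_2}\cdots AC^{r_k}$. The corresponding equation is Butcher's condition for the tree formed by a path of $k$ vertices starting at the root, with $r_i$ extra leaves at the $i$-th vertex. Theorem 2(a) therefore follows from the next statement.

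**Proposition 3.** *If $A$ is lower triangular, $C$ is diagonal and $(W_p)$ holds, then*
$$s\ge\frac{(p+1)^{3/2}}{3\sqrt2}-\frac{3(p-1)}4 .$$

The bound is trivial for $p\le2$, so assume $n=\lfloor(p-1)/2\rfloor\ge1$. For $k\le n$ put
$$V_k=\operatorname{span}\{w(A,C)x:|w|\le k\}.$$
There is a well-defined linear map $\rho:V_n\to\mathcal P_n$ sending $w(A,C)x$ to $w(J,M)1$. To see this, suppose $\Pi(A,C)x=0$ with $\deg\Pi\le n$. By $(W_p)$, for $0\le i\le n$,
$$\int_0^1\theta^i\,\Pi(J,M)1\,d\theta=b^\top C^i\Pi(A,C)x=0,$$
so the polynomial $\Pi(J,M)1\in\mathcal P_n$ vanishes.

We have $\rho(V_k)=\mathcal P_k$, and $\rho A=J\rho$, $\rho C=M\rho$ on $V_{n-1}$. Put $N_k=V_k\cap\ker\rho$, so that $\dim N_k=\dim V_k-(k+1)$. For $k<n$, both $A$ and $C$ map $V_k$ into $V_{k+1}$ and $N_k$ into $N_{k+1}$. By (3),
$$(CA-AC-A^2)V_k\subset N_{k+2}\qquad(k\le n-2).\tag{4}$$
Spaces of this kind are familiar in Runge–Kutta theory; compare the $Q$- and $D$-spaces of [9]. The new point is that they must grow.

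**Lemma 4.** *If operators on a finite-dimensional real space satisfy $\bar C\bar A-\bar A\bar C=\bar A^2$ and $\bar C$ is diagonalizable, then $\bar A^2=0$.*

*Proof.* This is the classical trace argument. Let $\partial$ be commutation with $\bar C$. Then $\partial(\bar A^r)=r\bar A^{r+1}$, so $\operatorname{tr}\bar A^r=0$ for all $r\ge2$, and $\bar A$ is nilpotent. Hence $\partial^r\bar A=r!\,\bar A^{r+1}=0$ for large $r$. Since $\partial$ is diagonalizable, $\partial\bar A=0$. ∎

**Lemma 5.** *Let $0\le k\le n-2$ and $\delta=\dim V_{k+2}-\dim V_k$. Then $\delta^2+\delta\ge k+4$.*

*Proof.* Let $F_j=\{v\in\mathbb R^s:v_1=\dots=v_j=0\}$. These spaces are invariant under $A$ and $C$. Call $j$ a *pivot* of a subspace $U$ if $U\cap F_{j-1}\ne U\cap F_j$. Then $\dim(U\cap F_j)$ is the number of pivots greater than $j$, and enlarging $U$ keeps all its pivots.

Let $S_+$ be the set of pivots of $V_{k+2}$ that are not pivots of $V_k$. Define $S_-$ in the same way from $N_{k+2}$ and $N_k$. Then $|S_+|=\delta$ and $|S_-|=\delta-2$. Put
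$$g_l(j)=\dim\rho(V_l\cap F_j)=\dim(V_l\cap F_j)-\dim(N_l\cap F_j),\qquad e_\pm(j)=|S_\pm\cap(j,s]|.$$
Then
$$g_{k+2}(j)-g_k(j)=e_+(j)-e_-(j).\tag{5}$$
The function $g_k$ decreases from $g_k(0)=k+1$ to $g_k(s)=0$. We bound its total decrease.

*Intervals avoiding $S_+\cup S_-$.* Let $I=(i,j]$ be such an interval of integers. For a subspace $U$, let $U^I$ be the projection of $U\cap F_i$ onto the coordinates in $I$. Its dimension is the number of pivots of $U$ in $I$. Therefore
$$V_k^I=V_{k+2}^I,\qquad N_k^I=N_{k+2}^I.$$
On $F_i$, the projection intertwines $A,C$ with their principal submatrices $A_I,C_I$. So $V_k^I$ and $N_k^I$ are invariant under $A_I$ and $C_I$. By (4), the operators induced on $V_k^I/N_k^I$ satisfy the relation of Lemma 4. The one induced by the diagonal matrix $C_I$ is diagonalizable. Hence $A_I^2V_k^I\subset N_k^I$.

Thus for each $v\in V_k\cap F_i$ there is $v'\in N_k\cap F_i$ with $A^2v-v'\in V_{k+2}\cap F_j$. Applying $\rho$ gives
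$$J^2\rho(V_k\cap F_i)\subset\rho(V_{k+2}\cap F_j).$$
Since $J$ is injective, $g_k(i)\le g_{k+2}(j)$. Write $e=e_+(j)+e_-(j)$. From (5) and $e_+(j)\le\delta$ we get
$$g_k(i)-g_k(j)\le e_+(j)-e_-(j)\le\min(e,\,2\delta-e).$$
Different maximal intervals avoiding $S_+\cup S_-$ have different values of $e\in\{0,\dots,2\delta-2\}$. Together they account for a decrease of at most
$$\sum_{e=0}^{2\delta-2}\min(e,2\delta-e)=\delta^2-1.$$

*The remaining positions.* At $j\in S_+$ we have $g_k(j-1)=g_k(j)$, because $j$ is not a pivot of $V_k$. At $j\in S_-$ the decrease is at most one.

Altogether $k+1\le(\delta^2-1)+(\delta-2)$. ∎

*Proof of Proposition 3.* Lemma 5 gives $\dim V_{k+2}-\dim V_k\ge\sqrt{k+4}-\frac12$. Sum over $0\le k\le n-2$, and use $\dim V_0=1$, $\dim V_1\ge2$ and $\dim V_{n-1}\le\dim V_n-1$:
$$2\dim V_n\ge4+\int_3^{n+2}\sqrt t\,dt-\frac{n-1}2\ge\frac23(n+2)^{3/2}+1-\frac n2.\tag{6}$$

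The pair $(A^\top,I-C)$, with $b$ and $x$ exchanged, also satisfies $(W_p)$. This follows by taking adjoints, because the reflection $\theta\mapsto1-\theta$ conjugates $(J^*,I-M)$ to $(J,M)$ in $L^2[0,1]$. Reversing the coordinates makes $A^\top$ lower triangular. So (6) also holds for
$$V_n'=\operatorname{span}\{w(A^\top,C)b:|w|\le n\}.$$
Since $2n\le p-1$, the conditions $(W_p)$ give $V_n'\perp N_n$. Hence
$$s\ge\dim V_n'+\dim V_n-(n+1)\ge\frac23(n+2)^{3/2}-\frac{3n}2 .$$
Finally use $n+2\ge(p+1)/2$ and $n\le(p-1)/2$. ∎

## 3. Repeated integration with few nodes

Representing a polynomial of degree $m$ by its values takes $m+1$ nodes, and Picard iteration pays this price for each integration. The next lemma pays only about $\sqrt{2m}$ nodes per integration when $\sqrt m\ll L\ll m$.

**Lemma 6.** *Let $m,L,R$ be positive integers with $R(R+1)/2\ge m+L$, and let $N=R(R+L-1)$. Let $C=\operatorname{diag}(\gamma_1,\dots,\gamma_N)$ have distinct real entries. Then there are a strictly lower triangular matrix $A$ and linear maps $\mathcal I:\mathcal P_m\to\mathbb R^N$ and $\mathcal O:\mathbb R^N\to\mathcal P$ such that*
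$$\mathcal O\,w(A,C)\,\mathcal I=w(J,M)\quad\text{on }\mathcal P_m,\qquad\text{for all }|w|\le L-1.$$
*If the $\gamma_i$ are rational, then $A,\mathcal I,\mathcal O$ can be chosen rational.*

*Proof.* **Step 1: negative degrees.** Let $\mathcal Q$ be the vector space with basis $(e_n)_{n\in\mathbb Z}$, and set
$$Je_n=e_{n+1},\qquad Me_n=(n+1)e_{n+1}.$$
Identifying $e_n$ with $\theta^n/n!$ for $n\ge0$, this extends the action on $\mathcal P$. Identity (3) still holds, and by induction
$$MJ^k=J^kM+kJ^{k+1}.\tag{7}$$

**Step 2: a generator with quadratic growth.** Put $n_0=1-L$, and $n_r=n_{r-1}+R-r$ for $1\le r<R$. The integer intervals $[n_r+r,\,n_r+R-1]$, $0\le r<R$, are consecutive and disjoint. Their union $\Omega$ starts at $n_0$ and has $R(R+1)/2\ge m+L$ elements. So
$$\mathcal Q_\Omega=\operatorname{span}\{e_n:n\in\Omega\}\supset\mathcal P_m.$$
Let $v=\sum_{r<R}\varepsilon^re_{n_r}$ and $x_{k,r}=J^kM^rv$. We claim that, for small $\varepsilon>0$,
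$$\{x_{k,r}:k+r\le R-1\}\ \text{ is a basis of }\mathcal Q_\Omega.\tag{8}$$

These vectors lie in $\mathcal Q_\Omega$, and their number equals its dimension. Fix $i\le R-1$. For $r\le i$ we have $J^{i-r}M^re_n=(n+1)\cdots(n+r)\,e_{n+i}$. So the span of the vectors $x_{i-r,r}$ contains
$$\sum_{l<R}\varepsilon^l\chi(n_l)\,e_{n_l+i}$$
for every polynomial $\chi$ of degree at most $i$. Given $r\le i$, choose $\chi(n)=\varepsilon^{-r}\prod_{l<r}(n-n_l)$. As $\varepsilon\to0$, the displayed vector tends to a nonzero multiple of $e_{n_r+i}$. The limits, for $0\le r\le i\le R-1$, form a basis of $\mathcal Q_\Omega$. This proves (8). Fix such a rational $\varepsilon$.

**Step 3: lifting the operators.** Put $\bar k=R+L-2$. Split the nodes into consecutive groups of size $R$, numbered $k=0,\dots,\bar k$. Let
$$\omega_k(z)=z^R-\sum_{r<R}\beta_{k,r}z^r$$
be the monic polynomial whose roots form group $k$. The vector $\omega_k(M)v$ is supported on $[n_0,\,1+\max\Omega]$, so it lies in $\mathbb Re_{n_0}+J\mathcal Q_\Omega$. Expand it using (8) and apply $J^k$. This gives numbers $\eta_{k,i,r}$ and $\lambda_k$ with
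$$x_{k,R}=\sum_{r<R}\beta_{k,r}x_{k,r}+\sum_{i+r\le R-1}\eta_{k,i,r}\,x_{k+i+1,r}+\lambda_ke_{n_0+k}.\tag{9}$$

Let $E$ be the $N$-dimensional space with basis $\xi_{k,r}$, where $0\le k\le\bar k$ and $0\le r<R$. Set $\xi_{k,r}=0$ for $k>\bar k$, and define
$$\xi_{k,R}:=\sum_{r<R}\beta_{k,r}\xi_{k,r}+\sum_{i+r\le R-1}\eta_{k,i,r}\,\xi_{k+i+1,r}.$$
Define linear maps $\tilde A,\tilde C:E\to E$ and $\Xi:E\to\mathcal Q$ on the basis by
$$\tilde A\xi_{k,r}=\xi_{k+1,r},\qquad\tilde C\xi_{k,r}=\xi_{k,r+1}+k\,\xi_{k+1,r},\qquad\Xi\xi_{k,r}=x_{k,r}.$$
Let $E_\nu$ be the span of the basis vectors with $k+r\le\nu$, and put $\mathcal Z_\nu=\operatorname{span}\{e_n:n\le n_0+\nu-R\}$.

For $\nu<\bar k$, both $\tilde A$ and $\tilde C$ map $E_\nu$ into $E_{\nu+1}$, and no first index above $\bar k$ occurs. By (7) and (9), for $\xi\in E_\nu$,
$$\Xi\tilde A\xi=J\Xi\xi,\qquad\Xi\tilde C\xi-M\Xi\xi\in\mathcal Z_{\nu+1}.$$
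Indeed, the only discrepancy on a basis vector is $-\lambda_ke_{n_0+k}$, which arises for $\xi_{k,R-1}$, and then $k\le\nu+1-R$.

Also $J$ and $M$ map $\mathcal Z_\nu$ into $\mathcal Z_{\nu+1}$. Induction on the length gives, for $\xi\in E_{R-1}$ and $|w|\le L-1$,
$$\Xi\,w(\tilde A,\tilde C)\xi-w(J,M)\,\Xi\xi\in\mathcal Z_{R-1+|w|}\subset\operatorname{span}\{e_n:n<0\}.$$
By (8), $\Xi:E_{R-1}\to\mathcal Q_\Omega$ is bijective. Let $\mathcal I$ be its inverse restricted to $\mathcal P_m$. Let $\mathcal O$ be $\Xi$ followed by deletion of the components of negative index. The required identity now holds for $(\tilde A,\tilde C)$.

**Step 4: triangular form.** Put $U_k=\operatorname{span}\{\xi_{l,r}:l\ge k\}$. Then $\tilde AU_k\subset U_{k+1}$ and $\tilde CU_k\subset U_k$. On $U_k/U_{k+1}$, the map $\tilde C$ is the companion matrix of $\omega_k$. So $\tilde C$ has the distinct eigenvalues $\gamma_1,\dots,\gamma_N$, and $U_k$ is spanned by the eigenvectors belonging to groups $l\ge k$. In the eigenbasis, $\tilde C$ becomes $C$ and $\tilde A$ becomes strictly lower triangular.

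For rational nodes, every step is linear algebra over $\mathbb Q$. ∎

## 4. Proof of Theorem 2(b)

Say that an explicit method has *dense order $\ell$* if there are polynomials $b_j(\theta)$ such that, for every smooth system,
$$U(\theta):=y_0+h\sum_jb_j(\theta)F(Y_j)=y(\theta h)+O(h^{\ell+1})$$
uniformly on $[0,1]$. Taking $\theta=1$ gives order $\ell$. Euler's method has dense order one.

We raise the order by defect correction, a classical idea (see Stetter [7]), and use Lemma 6 to solve the linearized error equation.

**Lemma 7.** *Suppose a method has dense order $\ell\ge1$. Let $1\le L\le\ell$, $p=\ell+L$ and $R=\lceil\sqrt{2(p+L)}\,\rceil$. One can obtain dense order $p$ by appending $p+R(R+L-1)$ explicit stages, at arbitrary distinct nodes in $[0,1]$.*

*Proof.* Operators on polynomials, and the maps $\mathcal I,\mathcal O$, act componentwise on vector-valued objects.

The difference between $U$ and the degree-$\ell$ Taylor polynomial of $y(\theta h)$ has bounded degree and is $O(h^{\ell+1})$ on $[0,1]$. So its coefficients are $O(h^{\ell+1})$. We may therefore truncate the $b_j$ to degree $\ell$. After this, $\partial_\theta^kU=O(h^k)$ for every $k\ge1$, and the chain rule gives $\partial_\theta^pF(U(\theta))=O(h^p)$.

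**The defect.** Take as stages the values of $U$ at the first $p$ new nodes. Let $P$ be the polynomial of degree less than $p$ interpolating $F(U(\theta))$ there. Then $P=F(U)+O(h^p)$ on $[0,1]$. Define
$$\Delta=y_0+hJP-U,\qquad e(\theta)=y(\theta h)-U(\theta).$$
The integral form of the ODE reads
$$e=\Delta+hJ\,[F(U+e)-P].\tag{10}$$
Hence $\Delta$, a polynomial of degree at most $p$, is $O(h^{\ell+1})$.

**The correction.** Apply Lemma 6 with $m=p$ and the remaining nodes $\gamma_1,\dots,\gamma_N$. Define recursively
$$E_i=(\mathcal I\Delta)_i+h\sum_{k<i}A_{ik}\big[F(U(\gamma_k)+E_k)-P(\gamma_k)\big].\tag{11}$$
Append the stages $U(\gamma_i)+E_i$, and take $U+\mathcal OE$ as the new output.

The term $y_0$ cancels in $\Delta$. So each $E_i$ is $h$ times a linear combination of earlier values of $F$, with coefficients independent of $h$ and $F$. We have thus defined an explicit Runge–Kutta method. By induction, $E_i=O(h^{\ell+1})$. Consequently, each new stage with prescribed node $\gamma$ equals $y(\gamma h)+O(h^2)$. Taking $F$ constant shows that its row sum is $\gamma$.

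**The order.** Let $\Gamma_r$ be the Taylor coefficients of $t\mapsto F'(y(t))$ at $0$. Since $2\ell+2\ge p$, every $z=O(h^{\ell+1})$ satisfies
$$F(U(\theta)+z)-P(\theta)=\sum_{r<L}h^r\theta^r\,\Gamma_rz+O(h^p).$$
Insert this into (10) and (11) and iterate. Writing $|r|=r_1+\dots+r_k$, we obtain
$$\begin{aligned}
e&=\sum_{k+|r|\le L-1}h^{k+|r|}\,\Gamma_{r_1}\cdots\Gamma_{r_k}\,JM^{r_1}\cdots JM^{r_k}\Delta+O(h^{p+1}),\\
E&=\sum_{k+|r|\le L-1}h^{k+|r|}\,\Gamma_{r_1}\cdots\Gamma_{r_k}\,AC^{r_1}\cdots AC^{r_k}\,\mathcal I\Delta+O(h^{p+1}).
\end{aligned}$$
The sums include $k=0$. The omitted terms are $O(h^L\cdot h^{\ell+1})=O(h^{p+1})$. The matrices $\Gamma_r$ act on the state space of the ODE, so they commute with $J,M,A,C,\mathcal I,\mathcal O$. Every word that occurs has length at most $L-1$. Lemma 6 therefore gives $\mathcal OE=e+O(h^{p+1})$. ∎

**Counting stages.** Start from Euler's method and reach order $6^4$ by steps with $L=1$. Then pass through the orders $7^4,8^4,\dots$, shortening the last step to end at the desired order.

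A step starting at $\ell=i^4$, $i\ge6$, has $L\le\ell$, $L=O(i^3)$ and $R=\sqrt{2\ell}+O(i)$. It costs
$$L\sqrt{2\ell}+O(i^4)\le\int_\ell^{\ell+L}\sqrt{2t}\,dt+O(i^4)$$
stages. Summing over $i\le p^{1/4}$ gives at most $\frac{2\sqrt2}3p^{3/2}+O(p^{5/4})$. The count does not depend on the nodes, and rational nodes give rational coefficients. This proves Theorem 2(b). ∎

## 5. From ODE methods to BSDE schemes

**Proposition 8.** *Let $(A,b,c)$ be an explicit $q$-stage method of order $p$ with $0=c_1<\dots<c_q<1$. In (1), take $a_{jk}=\alpha_{jk}=A_{jk}$ for $j\le q$, and $a_{q+1,k}=\alpha_{q+1,k}=b_k$ for $k\le q$, with $a_{q+1,q+1}=0$. Take all weights equal to one $\psi\in\mathcal B^{p-1}$. Then the scheme has order $p$, and it satisfies (2) on partitions with $h_i\le\kappa h_{i+1}$.*

*Proof.* We compare the scheme with Lawson's integrating-factor method [10]. In Steps 1–3, estimates on functions hold in every $C_b^k$ norm, uniformly over bounded subsets of $C_b^\infty$ and over the time step.

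**Step 1: the weights.** Let $P_\tau$ be the semigroup of $X$. For smooth problems it is bounded on each $C_b^k$, uniformly for $\tau\le T$, and $\partial_\tau P_\tau=P_\tau\mathcal L=\mathcal LP_\tau$ on $C_b^\infty$. Put $Q_\tau v(x)=\mathbb E[H^\psi_{0,\tau}v(X^x_\tau)]$. By Itô's formula,
$$v(X^x_\tau)=P_\tau v(x)+\int_0^\tau DP_{\tau-s}v(X_s^x)\,dW_s.$$
The Itô isometry then gives the first equality in
$$Q_\tau v=\int_0^1\psi(r)\,P_{r\tau}DP_{(1-r)\tau}v\,dr=DP_\tau v+O(\tau^{m+1})\qquad(\psi\in\mathcal B^m).\tag{12}$$
For the second, expand $s\mapsto P_sDP_{\tau-s}v$ at $s=0$ to order $m$ and use the moment conditions.

**Step 2: reduction to Lawson's method.** Fix a step. Write $h=h_i$, $v=u(t_{i+1},\cdot)$ and $\mathcal N(w)=f(\cdot,w,Dw)$. Started from exact data, the stages are $(y_j,z_j)(X_{t_{i,j}})$, where $(y_1,z_1)=(v,Dv)$ and
$$\begin{aligned}
y_j&=P_{c_jh}v+h\sum_{k<j}a_{jk}P_{(c_j-c_k)h}f(\cdot,y_k,z_k),\\
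z_j&=Q_{c_jh}v+h\sum_{k<j}a_{jk}Q_{(c_j-c_k)h}f(\cdot,y_k,z_k).
\end{aligned}$$
All time increments here are positive, because the nodes increase strictly. Define
$$w_j=P_{c_jh}v+h\sum_{k<j}a_{jk}P_{(c_j-c_k)h}\,\mathcal N(w_k).$$
All these functions are bounded in $C_b^\infty$. By (12) and induction on $j$,
$$y_j=w_j+O(h^{p+1}),\qquad z_j=Dw_j+O(h^p).\tag{13}$$

**Step 3: the local error.** For real $\tau$, let $G_\tau=\sum_{k\le p}\tau^k\mathcal L^k/k!$. Then $P_\tau=G_\tau+O(\tau^{p+1})$ for $\tau\ge0$, and $G_\tau G_{\tau'}=G_{\tau+\tau'}+O(h^{p+1})$ for $|\tau|,|\tau'|\le h$. On $\mathbb R\times C_b^\infty$ define the vector field
$$\Phi(\tau,w)=\big(1,\ G_{-\tau}\mathcal N(G_\tau w)\big).$$
By the PDE, the curve $\zeta(\tau)=(\tau,G_{-\tau}u(t_{i+1}-\tau,\cdot))$ satisfies $\zeta'=\Phi(\zeta)+O(\tau^p)$ and $\zeta(0)=(0,v)$. The points $\zeta_j=(c_jh,G_{-c_jh}w_j)$ satisfy
$$\zeta_j=(0,v)+h\sum_{k<j}a_{jk}\Phi(\zeta_k)+O(h^{p+1}).$$

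The map $\Phi$ is built from differential operators with $C_b^\infty$ coefficients and composition with $f$. So Taylor's formula holds for it, with remainders uniform on bounded sets. Butcher's tree expansions use only repeated substitution in Taylor's formula, and hence apply to $\zeta(h)$ and $\zeta_{q+1}$ with remainder $O(h^{p+1})$. The order conditions say that the two expansions agree. Applying $G_h$ gives $w_{q+1}=u(t_i,\cdot)+O(h^{p+1})$. With (13),
$$\hat Y_i-Y_{t_i}=O(h^{p+1}),\qquad\hat Z_i-Z_{t_i}=O(h^p)\tag{14}$$
uniformly. So the scheme has order $p$.

**Step 4: the global error.** We follow the stability argument of [5]. Let $\|\cdot\|$ be the $L^2$ norm, and let $K$ denote constants independent of the partition. Put
$$\mathsf y_i=\|Y_i-Y_{t_i}\|,\quad\mathsf z_i=\|Z_i-Z_{t_i}\|,\quad\mathsf v=\|(\mathrm{Id}-\mathbb E_{t_i})(Y_{i+1}-Y_{t_{i+1}})\|,$$
and $\Lambda=\mathsf y_{i+1}+\mathsf z_{i+1}+h^{-1/2}\mathsf v$. The weights are conditionally centred, so for $t\ge t_i$,
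$$\|\mathbb E_t[H^\psi_{t,\tau}\xi]\|\le K\tau^{-1/2}\|\xi-\mathbb E_{t_i}\xi\|.$$
By induction on $j$, the stages started from numerical data and from exact data differ by at most $K\Lambda$. With (14),
$$\mathsf y_i\le(\mathsf y_{i+1}^2-\mathsf v^2)^{1/2}+Kh\Lambda+Kh^{p+1},\qquad\mathsf z_i\le K\big(h^{-1/2}\mathsf v+h^{1/2}\Lambda+h^p\big).$$
For any $\eta\in(0,1)$, squaring gives
$$\begin{aligned}
\mathsf y_i^2&\le(1+h/\eta)\mathsf y_{i+1}^2-\mathsf v^2+K_0(h+\eta)\big(h\mathsf y_{i+1}^2+h\mathsf z_{i+1}^2+\mathsf v^2+h^{2p+1}\big),\\
h\mathsf z_i^2&\le K_0\big(\mathsf v^2+h^2\mathsf y_{i+1}^2+h^2\mathsf z_{i+1}^2+h^{2p+1}\big),
\end{aligned}$$
with $K_0$ independent of $\eta$. Add $\epsilon=1/(2K_0)$ times the second inequality to the first. For small $\eta$ and $|\pi|$, the coefficient of $\mathsf v^2$ is nonpositive, and $h_i\le\kappa h_{i+1}$ gives
$$\mathsf y_i^2+\epsilon h_i\mathsf z_i^2\le(1+Kh_i)\mathsf y_{i+1}^2+\tfrac\epsilon2h_{i+1}\mathsf z_{i+1}^2+Kh_i^{2p+1}.$$
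Here $\mathsf y_n=\mathsf z_n=0$, so the value of $h_n$ is irrelevant. The discrete Gronwall lemma gives $\max_i\mathsf y_i^2=O(|\pi|^{2p})$. Summing the inequality over $i$ then bounds $\sum_ih_i\mathsf z_i^2$ in the same way. ∎

**Proof of Theorem 1(b).** Apply Theorem 2(b) with $c_j=(j-1)/s_p$, and then Proposition 8. ∎

**Proof of Theorem 1(c).** Apply Proposition 8 to
$$\begin{array}{c|ccccc}
0\\
1/6&1/6\\
1/4&1/16&3/16\\
1/2&-1/8&3/8&1/4\\
3/4&1/8&0&1/8&1/2\\\hline
&0&0&2/3&-1/3&2/3
\end{array}$$
We check the eight conditions for order four. The weights are Milne's rule, which is exact for cubics; this gives four conditions. The vector $Ac=(0,0,\frac1{32},\frac18,\frac9{32})$ equals $c^2/2$ wherever $b_j\neq0$, so $b^\top Ac=\frac16$ and $b^\top CAc=\frac18$. Finally,
$$Ac^2=(0,0,\tfrac1{192},\tfrac5{192},\tfrac{17}{128}),\qquad A^2c=(0,0,0,\tfrac1{128},\tfrac{17}{256}),$$
so $b^\top Ac^2=\frac1{12}$ and $b^\top A^2c=\frac1{24}$. ∎

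## 6. Proof of Theorem 1(a)

Since $Y$ is scalar, ODE systems are not special cases of our BSDEs. We extract the word conditions from the forward diffusion instead.

Under either hypothesis of Theorem 1(a), the first backward step on a uniform grid of step $h$ satisfies
$$\mathbb E[Y_{n-1}-Y_{T-h}]=O(h^p)\tag{15}$$
for every smooth problem with $f=z^1$. Define, in dimension $q+1$,
$$A_{jk}=\alpha_{jk}\mathbf 1_{\{c_k<c_j\}},\qquad C=\operatorname{diag}(c_j),\qquad b_j=a_{q+1,j},\qquad x=\mathbf 1.$$
We show that these satisfy $(W_{p-1})$. Proposition 3 then gives $q+1\ge p^{3/2}/(3\sqrt2)-3(p-2)/4$, which implies the theorem.

**Test problems.** Let $B,S$ be skew-symmetric $d\times d$ matrices, $G=B+S^2/2$, and $\lambda\in\mathbb R^d$. Consider
$$dX_t=G^\top X_t\,dt+S^\top X_t\,dW^1_t,\qquad|X_0|=1,\qquad g(x)=\lambda\cdot x,\qquad f=z^1.$$
By Itô's formula, $|X_t|$ is constant. Multiply the coefficients and $g$ by a compactly supported smooth function equal to one near the unit sphere. This changes neither the solution nor the scheme. The PDE is then the backward Kolmogorov equation of a diffusion with $C_b^\infty$ coefficients, so the problem is smooth.

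Near the sphere, identify linear functions with their coefficient vectors. Then $P_\tau$ acts as $e^{\tau G}$, the first component of $D$ acts as $S$, and $u(T-\tau,\cdot)$ is $e^{\tau(G+S)}\lambda$.

**The error expansion.** Put $\Gamma(t)=e^{-tG}Se^{tG}=\sum_rt^r\Gamma_r$. All stages are linear functions of $X$, so we may write $Z^1_{n-1,j}=(e^{c_jhG}k_j)\cdot X_{t_{n-1,j}}$. By (1), (12) and $p$-admissibility,
$$k_j=\Gamma(c_jh)\Big(\lambda+h\sum_lA_{jl}k_l\Big)+O(h^p),\qquad Y_{n-1}=e^{hG}\Big(\lambda+h\sum_jb_jk_j\Big)\cdot X_{T-h}.$$
The exact value is $Y_{T-h}=e^{hG}\eta(h)\cdot X_{T-h}$, where $\eta'=\Gamma(t)\eta$ and $\eta(0)=\lambda$. Iterating both equations gives
$$\lambda+h\sum_jb_jk_j-\eta(h)=\sum_{\nu=1}^ph^\nu\,\Pi_\nu\lambda+O(h^{p+1}),\qquad\Pi_\nu=\sum_{k+|r|=\nu}\epsilon(r)\,\Gamma_{r_1}\cdots\Gamma_{r_k},\tag{16}$$
where, for $r=(r_1,\dots,r_k)$ with $k\ge1$,
$$\epsilon(r)=b^\top C^{r_1}AC^{r_2}\cdots AC^{r_k}\mathbf 1-\int_0^1M^{r_1}JM^{r_2}\cdots JM^{r_k}1\,d\theta.$$
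The numbers $\epsilon(r)$ with $k+|r|=\nu$ are exactly the errors in the word conditions of length $\nu-1$. Suppose $(W_{p-1})$ fails, and let $\nu\le p-1$ be minimal such that one of them is nonzero.

**The polynomial $\Pi_\nu$ is nonzero.** Regard $G,S$ as free noncommuting variables, and order monomials of equal degree lexicographically with $S>G$. The leading monomial of $\Gamma_r$ is $SG^r$. So that of $\Gamma_{r_1}\cdots\Gamma_{r_k}$ is $SG^{r_1}\cdots SG^{r_k}$. These are distinct for distinct $r$, hence $\Pi_\nu\ne0$. The substitution $G=B+S^2/2$ is invertible, so $\Pi_\nu$ is also a nonzero polynomial in $B,S$. Let $m$ be its degree.

**It is nonzero on some skew-symmetric pair.** Take the Euclidean space whose orthonormal basis consists of the words of length at most $m$ in two letters. Let $T_1,T_2$ prepend the respective letter, and send words of length $m$ to zero. Put $B=T_1-T_1^\top$ and $S=T_2-T_2^\top$, and let $\lambda$ be the empty word. The length-$m$ component of $\Pi_\nu\lambda$ reproduces the top-degree part of $\Pi_\nu$. Hence $\Pi_\nu\lambda\ne0$.

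Choose a unit vector $X_0$ with $(e^{TG}\Pi_\nu\lambda)\cdot X_0\ne0$. By (16) and the minimality of $\nu$,
$$\mathbb E[Y_{n-1}-Y_{T-h}]=h^\nu\,(e^{TG}\Pi_\nu\lambda)\cdot X_0+O(h^{\nu+1}).$$
Since $\nu<p$, this contradicts (15). ∎

## 7. Scope

The leading constants in the upper and lower bounds differ by a factor of four, and the optimal constant remains open. Apart from Theorem 1(c), the gains in stage count are asymptotic: for small $p$, the known ODE barriers and tableaux are better. As in [5], conditional expectations are taken to be exact. No claim is made about the size of the coefficients or error constants of the constructed methods.
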